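# Minimum-Cardinality Convex Approximation Sets Are Hard to Approximate for Four or More Objectives

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed number of objectives, convex approximation sets of polynomial cardinality can be computed efficiently for many multi-objective and parametric optimization problems. We ask how close such a set can get to the minimum cardinality for the given instance. If the $N$ images are listed explicitly, known covering algorithms give an approximation scheme for up to three objectives and a factor of $O(\log N)$ for every fixed number of objectives. We show that the logarithm is essentially unavoidable from four objectives on. For all fixed $\varepsilon,\gamma>0$, it is NP-hard to approximate the minimum cardinality of a $(1+\varepsilon)$-convex approximation set within $(\log N)^{1-\gamma}$. The same holds for ordinary approximation sets. With five objectives, it holds even if the output may have any fixed approximation factor below $(1+\varepsilon)^2$. The main step is a result in computational geometry: covering points in the plane by the fewest rectangles from a given axis-parallel family is NP-hard to approximate within $(\log N)^{1-\gamma}$.

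## 1 Introduction

A problem with several conflicting objectives usually has far too many non-dominated images to list them all. Papadimitriou and Yannakakis (2000) showed that a small loss in quality removes this obstacle. Under mild assumptions, polynomially many solutions suffice to match every feasible solution up to a factor of $1+\varepsilon$ in all objectives. Such a collection is an *approximation set*.

In a *convex approximation set*, introduced by Diakonikolas and Yannakakis (2008), a solution may instead be matched by a convex combination of images. These sets are also the approximation sets of parametric optimization (Helfrich et al., 2022), and weighted sum scalarizations suffice to compute them. Adaptive algorithms are given by Helfrich et al. (2025) and Nemesch et al. (2025, 2026). In the experiments of Nemesch et al. (2025), the inner approximation algorithm returns far fewer solutions than its predecessor for the same guarantee.

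Since a decision maker has to inspect the output, one would like a guarantee on its cardinality relative to the smallest possible one. For two objectives, this is well understood (Vassilvitskii and Yannakakis, 2005; Diakonikolas and Yannakakis, 2008, 2009). For ordinary approximation sets, Koltun and Papadimitriou (2007) prove NP-hardness for three objectives, and logarithmic inapproximability when the number of objectives is unbounded. Diakonikolas and Yannakakis (2008, 2009) obtain a constant factor for three objectives and a logarithmic factor for every fixed number. If the images are accessible only through an oracle, their algorithms relax the quality of the output to some $1+\varepsilon'>1+\varepsilon$. To our knowledge, it has been open whether the logarithm can be replaced by a constant for a fixed number $d\ge4$ of objectives.

The same gap is known in geometric covering, where these upper bounds originate (Clarkson, 1993; Brönnimann and Goodrich, 1995). Hitting halfspaces in $\mathbb R^3$ admits an approximation scheme (Mustafa and Ray, 2010). For halfspaces in $\mathbb R^4$, and for covering points by axis-parallel rectangles, the best known factor is logarithmic. Pach and Tardos (2013) prove lower bounds on $\varepsilon$-nets which show that rounding the natural linear program cannot do better. The complexity-theoretic lower bounds we are aware of are much weaker. Chan and Grant (2014) prove APX-hardness, and the bounds of Mustafa et al. (2015) grow with the dimension or with the complexity of the objects.

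### 1.1 Our Contribution

We close both gaps up to a lower-order term in the exponent. Theorem 6 shows that covering points by axis-parallel rectangles is NP-hard to approximate within $(\log N)^{1-\gamma}$ for every $\gamma>0$. Theorem 10 transfers this bound to minimum-cardinality approximation sets, convex or ordinary, for four objectives and every fixed $\varepsilon$. Table 1 shows the resulting picture.

**Table 1.** Approximability of the minimum cardinality of a $(1+\varepsilon)$-convex approximation set for $N$ listed images.

| objectives | achievable | NP-hard |
|---|---|---|
| $d\le 3$ | every constant $>1$ | |
| $d=4$ | $O(\log N)$ | $(\log N)^{1-\gamma}$ |
| fixed $d\ge5$ | $O(\log N)$ | $(\log N)^{1-\gamma}$, even for output quality $1+\varepsilon'<(1+\varepsilon)^2$ |

Weighted sums are trivial to solve in our instances, so the lower bounds apply to every general polynomial-time method. They also hold for multi-objective shortest path, assignment, and linear programming problems.

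The proof builds on earlier ideas. Reducing two-prover games to set cover is due to Lund and Yannakakis (1994); see also Feige (1998). Representing a variable by subsets of its labels is familiar from the biased long code (Dinur et al., 2005). Our rectangles are defined by digit prefixes, as in Pach and Tardos (2013).

The difficulty is that an arbitrary set system cannot be drawn with rectangles. We therefore represent each set by many rectangles, which a cover may treat inconsistently. The new ingredient is a random walk that evades any sparse choice of rectangles while keeping its position exactly uniform. It turns every small cover into a good strategy for the game.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, compare vectors componentwise, and take logarithms to base two. An instance of a $d$-objective problem consists of a set $X$ of feasible solutions and a map $f\colon X\to\mathbb R^d_{\ge0}$. All objectives are minimized, $Y=f(X)$ is the set of *images*, and $d$ is a constant.

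In a *list instance*, the images $y^1,\dots,y^N\in\mathbb Q^d_{>0}$ are given explicitly, and we identify solutions with their images. This is the multi-objective integer linear program $\min\{\sum_j x_jy^j:\sum_jx_j=1,\ x\in\{0,1\}^N\}$.

### 2.1 Multi-Objective Approximation

**Definition 1.** A set $R\subseteq X$ is a *$(1+\varepsilon)$-approximation set* if every $y\in Y$ satisfies $\bar y\le(1+\varepsilon)y$ for some $\bar y\in f(R)$. It is a *$(1+\varepsilon)$-convex approximation set* if every $y\in Y$ satisfies this for some $\bar y\in\operatorname{conv}f(R)$. The minimum cardinalities are denoted by $\mathrm{OPT}_\varepsilon$ and $\mathrm{OPT}^{\mathrm{cx}}_\varepsilon$.

Clearly, $\mathrm{OPT}^{\mathrm{cx}}_\varepsilon\le\mathrm{OPT}_\varepsilon$. The upper bounds in Table 1 follow from known techniques. We include the short argument for comparison.

**Proposition 1.** *For list instances, finding a smallest $(1+\varepsilon)$-convex approximation set reduces in polynomial time to finding a smallest subset of $Y$ that meets each of $N^{O(d)}$ halfspaces in $\mathbb R^d$. It can be approximated within $O(\log N)$, and within every constant greater than one if $d\le3$.*

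*Proof.* By separation, $(1+\varepsilon)y\in\operatorname{conv}(R)+\mathbb R^d_{\ge0}$ holds if and only if $\min_{r\in R}w^{\mathsf T}r\le(1+\varepsilon)w^{\mathsf T}y$ for all $w\ge0$. Hence, $R$ is a convex approximation set if and only if it meets
$$H_w=\Big\{v: w^{\mathsf T}v\le(1+\varepsilon)\min_{y\in Y}w^{\mathsf T}y\Big\}$$
for all nonzero $w\ge0$. The set $H_w\cap Y$ is constant on each face of the arrangement formed by the hyperplanes $w^{\mathsf T}(y-(1+\varepsilon)y')=0$, $y,y'\in Y$, and the coordinate hyperplanes. One weight per face therefore suffices. The greedy algorithm gives the first bound. The approximation scheme of Mustafa and Ray (2010) for hitting halfspaces in $\mathbb R^3$ gives the second. ∎

### 2.2 Two-Prover Games

**Definition 2.** A *game* consists of a bipartite multigraph with edge set $E$, an alphabet $\Sigma$ with $|\Sigma|\ge2$, and a relation $R_e\subseteq\Sigma\times\Sigma$ for each $e\in E$. The edge $e$ has left endpoint $u(e)$ and right endpoint $w(e)$. A labeling $\lambda$ of the vertices *satisfies* $e$ if $(\lambda(u(e)),\lambda(w(e)))\in R_e$. The *value* of the game is the largest fraction of edges satisfied by a labeling.

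We use two published results on *projection games*, in which each left label has at most one partner in each relation.

- Moshkovitz and Raz (2010) reduce 3-SAT formulas of size $s$ to projection games with $s^{1+o(1)}\operatorname{poly}(1/\rho)$ edges and $\log|\Sigma|\le\operatorname{poly}(1/\rho)$. The value is $1$ for satisfiable formulas and at most $\rho$ otherwise. Here, $\rho$ may depend on $s$.
- Dinur and Steurer (2014) show that the $k$-fold parallel repetition of a projection game of value at most $\rho$ has value at most $(2\sqrt\rho/(1+\rho))^{k/2}\le(4\rho)^{k/4}$.

Together, they give the following.

**Theorem 2.** *There is a constant $c_0$ with the following property. Given a 3-SAT formula of size $s$, a number $\rho\in(0,1/8]$, and $k\in\mathbb N_{>0}$, one can construct a game with*
$$|E|\le(s/\rho)^{c_0k}\qquad\text{and}\qquad\log|\Sigma|\le k\rho^{-c_0}$$
*in time polynomial in $(s/\rho)^k$ and $|\Sigma|$. Its value is $1$ if the formula is satisfiable and at most $(4\rho)^{k/4}$ otherwise.*

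We assume that all relations are nonempty, since an empty relation already shows that the formula is unsatisfiable.

## 3 The Rectangle Cover Problem

**Definition 3.** An instance of *rectangle cover* consists of finitely many points in the plane and a finite family of axis-parallel rectangles whose union contains them. A *cover* is a subfamily whose union contains all the points. The minimum cardinality of a cover is denoted by $\tau$.

In this section, a game and a power of two $g\ge2$ are given. We construct an instance with $M$ rectangles such that $\tau\le M/g$ if the game has value $1$, and $\tau>M/20$ if its value is small. We first describe the building block for one prover and analyze it in Lemma 3. Lemmas 4 and 5 combine two such blocks, and Theorem 6 fixes the parameters.

Identify $\Sigma$ with a subset of $\mathbb F_g^r$, where $r=\lceil\log_g|\Sigma|\rceil$. Let $h_1,\dots,h_m$ be the affine functions from $\mathbb F_g^r$ to $\mathbb F_g$, so that $m=g^{r+1}\le g^2|\Sigma|$. We call $c\in[m]$ a *color* and set
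$$T_c=\{\sigma\in\Sigma:h_c(\sigma)=0\}.$$
For a uniformly random color $c$, the events $\sigma\in T_c$ have probability $1/g$ and are pairwise independent. Further, let
$$L=4g\lceil\log|\Sigma|\rceil\qquad\text{and}\qquad Q=20Lm.$$
Digits are elements of $\mathbb Z_Q$, and we regard $[m]$ as a subset of $\mathbb Z_Q$.

**Definition 4.** A *cell* is a tuple $(i,\kappa,\xi,c)\in[L]\times\mathbb Z_Q^{L-1}\times\mathbb Z_Q\times[m]$, and $c$ is its color. It *contains* a pair $(z,z')\in\mathbb Z_Q^L\times\mathbb Z_Q^L$ if
$$(z'_1,\dots,z'_{i-1},z_{i+1},\dots,z_L)=\kappa,\qquad z_i=\xi,\qquad z'_i=\xi+c.$$
The *list* $U(z,z')$ consists of the labels that lie in no set $T_c$ for which a cell of color $c$ contains $(z,z')$.

A cell thus prescribes exactly the digits $z_i,\dots,z_L$ and $z'_1,\dots,z'_i$. For each $i$, the pair $(z,z')$ lies in one cell with first entry $i$ if $z'_i-z_i\in[m]$, and in none otherwise.

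Given a set $C$ of forbidden cells, Algorithm 1 rewrites $z$ into $z'$ digit by digit. It tries to collect many colors without entering a cell of $C$. It is used only in the analysis.

**Algorithm 1.** The evading walk.

*Input:* a set $C$ of cells and $z\in\mathbb Z_Q^L$. *Output:* $z'\in\mathbb Z_Q^L$.

For $i=1,\dots,L$:

1. Set $\kappa\gets(z'_1,\dots,z'_{i-1},z_{i+1},\dots,z_L)$ and draw $c\in[m]$ uniformly at random.
2. If $(i,\kappa,z_i,c)\notin C$, *accept* the color $c$ and set $z'_i\gets z_i+c$.
3. Otherwise, *reject* it. Draw $(\tilde\xi,\tilde c)$ uniformly from the pairs with $(i,\kappa,\tilde\xi,\tilde c)\in C$, and set $z'_i\gets\tilde\xi+\tilde c$.

**Lemma 3.** *Let $C$ contain a fraction $\beta$ of all cells, and let $z$ be uniformly random. With probability at least $3/4-2\beta$, no cell of $C$ contains $(z,z')$ and $|U(z,z')|<40g$.*

*Proof.* We first show by induction that $(z'_1,\dots,z'_{i-1},z_i,\dots,z_L)$ is uniform on $\mathbb Z_Q^L$ at the start of iteration $i$. This holds for $i=1$. If it holds for $i$, then $\kappa$ is uniform and, given $\kappa$, the pair $(z_i,c)$ is uniform on $\mathbb Z_Q\times[m]$. Step 3 replaces this pair, whenever it lies in a certain subset, by a uniform element of the same subset. This preserves the uniform distribution. The digit $z'_i$ is the sum of the two entries of the resulting pair, so it is uniform given $\kappa$. This completes the induction.

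In particular, the cell examined in iteration $i$ is uniform among the cells with first entry $i$. The expected number of rejections is therefore $\beta L$.

Call an iteration an *accident* if it rejects and nevertheless $z'_i-z_i\in[m]$. Given $\kappa$, we may draw $(\tilde\xi,\tilde c)$ in advance, independently of $(z_i,c)$, whenever such a pair exists. Since $z_i$ is uniform given $\kappa$, we have $\tilde\xi+\tilde c-z_i\in[m]$ with probability $m/Q$. Hence, an accident occurs in some iteration with probability at most $Lm/Q=1/20$. Without accidents, the cells containing $(z,z')$ are exactly those examined in accepting iterations, and none of them is in $C$.

It remains to bound the list. Let $U_0=\Sigma$. Let $U_i=U_{i-1}\setminus T_c$ if iteration $i$ accepts $c$, and $U_i=U_{i-1}$ otherwise. Then $U(z,z')\subseteq U_L$. Call iteration $i$ *wasted* if it rejects, or if
$$|U_{i-1}|\ge40g\qquad\text{and}\qquad|T_c\cap U_{i-1}|<\frac{|U_{i-1}|}{2g}.\tag{1}$$
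The color $c$ is independent of $U_{i-1}$. Given $U_{i-1}$, the variable $|T_c\cap U_{i-1}|$ has mean $|U_{i-1}|/g$ and, by pairwise independence, variance at most $|U_{i-1}|/g$. By Chebyshev's inequality, (1) has probability at most $4g/(40g)=1/10$.

The expected number of wasted iterations is thus at most $(1/10+\beta)L$. By Markov's inequality, at least $L/2$ iterations are wasted with probability at most $1/5+2\beta$. If fewer are wasted, then $|U_L|<40g$. Indeed, otherwise every iteration that is not wasted removes at least a fraction $1/(2g)$ of the current set, which gives the contradiction
$$|U_L|\le|\Sigma|\Big(1-\frac1{2g}\Big)^{L/2}\le|\Sigma|\,e^{-L/(4g)}\le1.$$
The total failure probability is at most $1/20+1/5+2\beta=1/4+2\beta$. ∎

We now define the instance. A *position* is a tuple $(a,b,a',b',e,e')$ with $a,b,a',b'\in\mathbb Z_Q^L$ and $e,e'\in E$. Fix linear orders on $\mathbb Z_Q$ and $E$. The two coordinates of a position in the plane are the lexicographic ranks of the strings
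$$(a_L,\dots,a_1,\ e,\ b'_1,\dots,b'_L)\qquad\text{and}\qquad(b_L,\dots,b_1,\ e',\ a'_1,\dots,a'_L).$$
There are two kinds of rectangles.

- A *left rectangle* is specified by $a$, $e$, and a cell. It contains the positions with these values of $a$ and $e$ for which the cell contains $(b,b')$.
- A *right rectangle* is specified by $b$, $e'$, and a cell. It contains the positions with these values of $b$ and $e'$ for which the cell contains $(a,a')$.

These are indeed axis-parallel rectangles. A left rectangle prescribes the prefix $(a_L,\dots,a_1,e,b'_1,\dots,b'_i)$ of the first string and the prefix $(b_L,\dots,b_i)$ of the second. Each prefix defines an interval of ranks. Right rectangles are symmetric. The two kinds are equally numerous, and their total number is $M=2|E|\,Q^{2L}Lm$.

A position is a *point* of the instance if there is an edge $\hat e\in E$ with
$$u(\hat e)=u(e),\qquad w(\hat e)=w(e'),\qquad R_{\hat e}\cap\big(U(b,b')\times U(a,a')\big)=\emptyset.\tag{2}$$
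Since $R_{\hat e}\ne\emptyset$, one of the two lists of a point differs from $\Sigma$. Hence, every point lies in some rectangle.

There are $|E|^2Q^{4L}$ positions. The total number $N$ of points and rectangles therefore satisfies
$$\log N=O\big(\log|E|+g\log|\Sigma|\cdot\log(g|\Sigma|)\big),\tag{3}$$
and the instance can be constructed in time exponential in the right-hand side of (3).

**Lemma 4.** *If the game has value $1$, then $\tau\le M/g$.*

*Proof.* Let $\lambda$ satisfy all edges. Select each left rectangle whose edge $e$ and color $c$ satisfy $\lambda(u(e))\in T_c$. Select each right rectangle whose edge $e'$ and color $c$ satisfy $\lambda(w(e'))\in T_c$. Every label lies in exactly $m/g$ of the sets $T_c$, so we select $M/g$ rectangles.

Consider a point and an edge $\hat e$ as in (2). Since $\lambda$ satisfies $\hat e$, we have $\lambda(u(e))\notin U(b,b')$ or $\lambda(w(e'))\notin U(a,a')$. In the first case, some cell of a color $c$ with $\lambda(u(e))\in T_c$ contains $(b,b')$. The corresponding left rectangle is selected and contains the point. The second case is symmetric. ∎

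**Lemma 5.** *If the game has value at most $1/(6000g^2)$, then $\tau>M/20$.*

*Proof.* Suppose that $\mathcal C$ is a cover with $|\mathcal C|\le M/20$. Let $\beta_{\mathrm l}$ and $\beta_{\mathrm r}$ be the fractions of the left and right rectangles that belong to $\mathcal C$. Then $\beta_{\mathrm l}+\beta_{\mathrm r}\le1/10$. Let $C_{\mathrm l}(a,e)$ be the set of cells whose left rectangle for $a$ and $e$ is in $\mathcal C$. Define $C_{\mathrm r}(b,e')$ analogously.

We construct a random labeling. First, draw $a,b\in\mathbb Z_Q^L$ uniformly and independently. Then, treat all non-isolated vertices independently as follows.

- A left vertex draws a uniform incident edge $e$ and runs Algorithm 1 on $C_{\mathrm l}(a,e)$ and $b$ to obtain $b'$. It takes a uniform label from $U(b,b')$.
- A right vertex draws a uniform incident edge $e'$ and runs Algorithm 1 on $C_{\mathrm r}(b,e')$ and $a$ to obtain $a'$. It takes a uniform label from $U(a,a')$.

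If a list is empty, the label is arbitrary.

Let $\hat e\in E$ be uniformly random, and consider the choices $e,b'$ of its left endpoint and $e',a'$ of its right endpoint. The left endpoint is distributed proportionally to its degree, so $e$ is uniform on $E$. It is also independent of $(a,b)$. Thus, $b$ is uniform given $(a,e)$, and the expected fraction of cells in $C_{\mathrm l}(a,e)$ is $\beta_{\mathrm l}$. By Lemma 3, the left walk fails with probability at most $1/4+2\beta_{\mathrm l}$. Likewise, the right walk fails with probability at most $1/4+2\beta_{\mathrm r}$. Both succeed with probability at least
$$1-\tfrac12-2(\beta_{\mathrm l}+\beta_{\mathrm r})\ge\tfrac3{10}.$$

In this event, no rectangle of $\mathcal C$ contains the position $(a,b,a',b',e,e')$. Since $\mathcal C$ is a cover, this position is not a point. The first two conditions in (2) hold, so the third fails: $R_{\hat e}$ meets $U(b,b')\times U(a,a')$. Both lists have fewer than $40g$ elements, and the two labels are drawn independently from them. Hence, $\hat e$ is satisfied with conditional probability at least $(40g)^{-2}$.

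The expected fraction of satisfied edges is therefore at least $\frac3{10}(40g)^{-2}>1/(6000g^2)$, a contradiction. ∎

This leads to the central theorem on rectangles.

**Theorem 6.** *Let $N$ denote the number of points and rectangles in a rectangle cover instance.*

1. *For every $\gamma\in(0,1)$, approximating $\tau$ within $(\log N)^{1-\gamma}$ is NP-hard.*
2. *There is a constant $c_1>0$ such that $\tau$ cannot be approximated within $c_1\log N/(\log\log N)^2$ in polynomial time, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(s^{O(\log\log s)})$.*

*Proof.* Consider a formula of sufficiently large size $s$, and write $\delta=1/(6000g^2)$. We choose $g$, $\rho$, and $k$ with $(4\rho)^{k/4}\le\delta$. By Theorem 2 and Lemmas 4 and 5, approximating $\tau$ within $g/20$ then decides satisfiability.

For the first claim, let $g$ be the largest power of two not exceeding $(\log s)^{1/(1+\gamma)}$. Let $k=\lceil16c_0/\gamma\rceil$, and let $1/\rho=\lceil4\delta^{-4/k}\rceil$. Then $\log|E|=O(\log s)$ and
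$$\log|\Sigma|=O(g^{8c_0/k})=O(g^{\gamma/2}).$$
The right-hand side of (3) is $O(\log s+g^{1+\gamma})=O(\log s)$, so the reduction takes polynomial time. Since $1/(1+\gamma)>1-\gamma$, we have $g/20>(\log N)^{1-\gamma}$ for large $s$.

For the second claim, let $g$ be the largest power of two not exceeding $\log s/\log\log s$. Let $\rho=1/8$ and $k=4\lceil\log(1/\delta)\rceil$. Then $\log|\Sigma|=O(\log g)$ and $\log|E|=O(\log s\cdot\log g)$. The right-hand side of (3) is $O(\log s\cdot\log\log s)$. Hence, the reduction takes time $s^{O(\log\log s)}$, and $g=\Omega(\log N/(\log\log N)^2)$. ∎

## 4 Rectangle Covers as Approximation Sets

In this section, a rational $\varepsilon>0$ is fixed, and a rectangle cover instance with $n\ge1$ points is given. Replace each coordinate of each point by its rank, breaking ties arbitrarily, and discard rectangles without points. The points whose coordinate lies in a given interval have consecutive ranks. We may thus assume that the points have pairwise distinct first coordinates and pairwise distinct second coordinates in $[n]$. Every rectangle then has the form $[j^-,j^+]\times[q^-,q^+]$ with endpoints in $[n]$.

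Each reduction below has one image per rectangle, one image per point, and some auxiliary images that we call *anchors*. The anchors approximate all rectangle images. Approximating a point image requires that image itself or a rectangle containing the point.

We use the constants
$$B=2(n+1)^2,\qquad H=\frac{(2+\varepsilon)B}{\varepsilon},\qquad\theta=\frac1{16n},\qquad\Gamma=(2n+1)H,$$
and the smallest integer $\Lambda>2(1+\varepsilon)(\Gamma+1)/\theta$. Note that $H>B$ and $H+B=(1+\varepsilon)(H-B)$.

**Lemma 7.** *One can construct in polynomial time a list instance with four objectives such that $(n+1)\tau\le\mathrm{OPT}^{\mathrm{cx}}_\varepsilon\le2(n+1)\tau$.*

*Proof.* Stack $n+1$ copies of the rectangle cover instance by shifting the second coordinates by multiples of $n$. The stacked instance has optimum $(n+1)\tau$. Its points $(j,q)$ have $j\in[n]$ and pairwise distinct $q\in[K]$, where $K=n(n+1)$.

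Define
$$y(q^-,q^+,u,v)=\big(\Lambda^{q^-},\ \Lambda^{-q^+},\ H+u,\ H+u^2-2(n+1)u+v\big).$$
The list consists of

- the image $y\big(q^-,q^+,\frac{j^-+j^+}2,-\big(\frac{j^+-j^-}2\big)^2\big)$ for each rectangle $[j^-,j^+]\times[q^-,q^+]$,
- the anchors $y(0,K+1,i+\frac12,0)$ for $i=0,\dots,n$, and
- the image $y^{j,q}/(1+\varepsilon)$ for each point $(j,q)$, where $y^{j,q}=y(q,q,j,\frac14-\theta)$.

The last two components of all rectangle images, anchors, and vectors $y^{j,q}$ lie in $[H-B,H+B]$. Thus, all images are positive, and their encoding length is polynomial. Moreover, every anchor $(1+\varepsilon)$-approximates every rectangle image.

For $j\in[n]$, consider the affine function
$$\varphi_j(y)=(y_4-H)+2(n+1-j)(y_3-H)+j^2.$$
It is non-decreasing in every component, and $\varphi_j\ge-\Gamma$ on $\mathbb R^4_{\ge0}$. Direct substitution gives $\varphi_j(y(q^-,q^+,u,v))=(u-j)^2+v$. This has three consequences.

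- (a) On a rectangle image, $\varphi_j=(j-j^-)(j-j^+)$. This is at most $0$ if $j\in[j^-,j^+]$ and at least $1$ otherwise.
- (b) On an anchor, $\varphi_j\ge\frac14$, with equality for $i\in\{j-1,j\}$.
- (c) $\varphi_j(y^{j,q})=\frac14-\theta$.

For the upper bound, let $R$ consist of all anchors and the images of a minimum cover. Then $|R|=(n+1)(\tau+1)\le2(n+1)\tau$. Only the point images remain to be checked.

Let $(j,q)$ be a point. Let $r\in R$ be the image of a rectangle containing it, and write $r_3=H+u_r$. Set $\mu=1/(4n)$ and $u=(j-\mu u_r)/(1-\mu)$. Then
$$|u-j|=\frac{\mu\,|j-u_r|}{1-\mu}\le\frac13.$$
Hence, some convex combination $h$ of the anchors $j-1$ and $j$ has $h_3=H+u$. By (b), $\varphi_j(h)=\frac14$.

The vector $\bar y=\mu r+(1-\mu)h$ satisfies $\bar y_3=H+j=y^{j,q}_3$. By (a) and (c),
$$\varphi_j(\bar y)\le\frac{1-\mu}4=\frac14-\theta=\varphi_j(y^{j,q}),$$
and therefore $\bar y_4\le y^{j,q}_4$. In the first two components, both $r$ and $h$ are at most $y^{j,q}$. Thus, $\bar y\le y^{j,q}$, as required.

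For the lower bound, let $R$ be any $(1+\varepsilon)$-convex approximation set and let $(j,q)$ be a point. We claim that $R$ contains the image of this point or of a rectangle containing it. Suppose not, and let $\bar y\le y^{j,q}$ be a convex combination of elements of $R$.

Call an image *remote* if it belongs to another point, or to a rectangle with $q\notin[q^-,q^+]$. A remote image has first component at least $\Lambda^{q+1}/(1+\varepsilon)$ or second component at least $\Lambda^{1-q}/(1+\varepsilon)$. Since $\bar y_1\le\Lambda^q$ and $\bar y_2\le\Lambda^{-q}$, the total coefficient $\omega$ of the remote images is at most $2(1+\varepsilon)/\Lambda$.

Every other element of $R$ is an anchor or the image of a rectangle with $j\notin[j^-,j^+]$. By (a) and (b), it has $\varphi_j\ge\frac14$. By the choice of $\Lambda$,
$$\varphi_j(\bar y)\ge\frac{1-\omega}4-\omega\Gamma\ge\frac14-\omega(\Gamma+1)>\frac14-\theta.$$
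This contradicts $\bar y\le y^{j,q}$ and (c), and proves the claim.

Replacing each point image in $R$ by a rectangle containing that point now gives a cover of the stacked instance with at most $|R|$ members. ∎

For ordinary approximation sets, a single anchor suffices.

**Lemma 8.** *One can construct in polynomial time a list instance with four objectives such that $\tau\le\mathrm{OPT}_\varepsilon\le\tau+1$.*

*Proof.* Take the image $(\Lambda^{q^-},\Lambda^{-q^+},H+j^-,H-j^+)$ for each rectangle and the anchor $(1,\Lambda^{-n-1},H,H)$. For each point $(j,q)$, take the image $(\Lambda^q,\Lambda^{-q},H+j,H-j)/(1+\varepsilon)$.

The anchor $(1+\varepsilon)$-approximates all rectangle images. It approximates no point image, because $H>H-j$. A rectangle image approximates a point image if and only if the rectangle contains the point. No point image approximates another one, since the values of $q$ are distinct and $\Lambda>1+\varepsilon$.

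Hence, a cover together with the anchor is an approximation set. Conversely, every approximation set yields a cover of at most the same cardinality, as in Lemma 7. ∎

A fifth objective makes the reduction robust against a relaxed approximation factor.

**Lemma 9.** *Let $\varepsilon'\ge\varepsilon$ be a fixed rational number with $1+\varepsilon'<(1+\varepsilon)^2$. One can construct in polynomial time a list instance with five objectives such that $\mathrm{OPT}_\varepsilon\le\tau+1$ and $\mathrm{OPT}^{\mathrm{cx}}_{\varepsilon'}\ge\tau$.*

*Proof.* Let $\eta=1-(1+\varepsilon')/(1+\varepsilon)^2>0$, and let $\Delta>4(1+\varepsilon')/\eta$ be an integer. The list consists of

- $(\Delta^{j^-},\Delta^{-j^+},\Delta^{q^-},\Delta^{-q^+},1+\varepsilon)$ for each rectangle,
- $(\Delta^j,\Delta^{-j},\Delta^q,\Delta^{-q},1)$ for each point, and
- the anchor $(1,\Delta^{-n-1},1,\Delta^{-n-1},(1+\varepsilon)^2)$.

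The anchor $(1+\varepsilon)$-approximates all rectangle images, and each rectangle image approximates the images of its points. Thus, $\mathrm{OPT}_\varepsilon\le\tau+1$.

Now let $y$ be the image of a point, and let $\bar y\le(1+\varepsilon')y$ be a convex combination of images. By the fifth component, the anchor has coefficient at most $1-\eta$. The image of any other point, or of a rectangle not containing the point, exceeds $y$ by a factor of at least $\Delta$ in one of the first four components. These images have total coefficient at most $4(1+\varepsilon')/\Delta<\eta$.

So the combination uses $y$ itself or a rectangle containing the point. As before, every $(1+\varepsilon')$-convex approximation set yields a cover of at most the same cardinality. ∎

We can now prove the main result.

**Theorem 10.** *Fix $d\ge4$, a rational $\varepsilon>0$, and $\gamma\in(0,1)$. For list instances with $d$ objectives and $N$ images, the following tasks are NP-hard.*

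1. *Approximating $\mathrm{OPT}^{\mathrm{cx}}_\varepsilon$ within $(\log N)^{1-\gamma}$.*
2. *Approximating $\mathrm{OPT}_\varepsilon$ within $(\log N)^{1-\gamma}$.*
3. *For $d\ge5$ and fixed rational $\varepsilon'\ge\varepsilon$ with $1+\varepsilon'<(1+\varepsilon)^2$, finding a $(1+\varepsilon')$-convex approximation set of cardinality at most $(\log N)^{1-\gamma}\,\mathrm{OPT}_\varepsilon$.*

*Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(s^{O(\log\log s)})$, none of the three tasks is solvable in polynomial time even with the factor $c_2\log N/(\log\log N)^2$, for some constant $c_2>0$.*

*Proof.* Adding objectives with constant value one changes no approximation set. It therefore suffices to consider $d=4$ for the first two tasks and $d=5$ for the third.

By Lemmas 7, 8, and 9, respectively, solving a task with factor $\phi$ approximates $\tau$ within $2\phi$. The number $N$ of images is polynomial in the number $N_0$ of points and rectangles. Hence, $2(\log N)^{1-\gamma}\le(\log N_0)^{1-\gamma/2}$ for large $N_0$, and the first part of Theorem 6 applies. The last statement follows in the same way from its second part. ∎

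The result carries over to standard problem classes.

**Corollary 11.** *Fix $d\ge4$, a rational $\varepsilon>0$, and $\gamma\in(0,1)$, and let $\langle I\rangle$ be the encoding length of an instance. Approximating the following quantities within $(\log\langle I\rangle)^{1-\gamma}$ is NP-hard.*

1. *$\mathrm{OPT}^{\mathrm{cx}}_\varepsilon$ and $\mathrm{OPT}_\varepsilon$ for the $d$-objective shortest path, spanning tree, and assignment problems.*
2. *$\mathrm{OPT}^{\mathrm{cx}}_\varepsilon$ for $d$-objective linear programs.*
3. *The fewest solutions that contain a $(1+\varepsilon)$-approximate minimizer of $f_d+\sum_{i<d}\lambda_if_i$ for every $\lambda\in\mathbb R^{d-1}_{\ge0}$, for the problems in item 1.*
4. *The fewest points from a given set in $\mathbb R^4$ that meet all halfspaces of a given family.*

*Proof.* The instances of Theorem 10 have encoding length polynomial in $N$. Since $\gamma$ is arbitrary, polynomial changes in size and constant losses in the factor do not matter.

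For item 1, use $N$ parallel edges with costs $y^1,\dots,y^N$. For the assignment problem, use an $N\times N$ cost matrix with these vectors in its first row and zeros elsewhere.

For item 2, drop the integrality constraints from the list instance. A convex approximation set of the list is one of the linear program. Conversely, by Carathéodory's theorem, each solution of the linear program can be replaced by at most $d+1$ listed images. The two optima thus differ by a factor of at most $d+1$.

Item 3 follows from the characterization by weights in the proof of Proposition 1. Since $Y$ is finite, continuity allows us to restrict to weights with $w_d>0$, and these can be scaled to $w_d=1$. Item 4 follows from the reduction in Proposition 1. ∎

## 5 Conclusion

The approximability of minimum-cardinality convex approximation sets changes sharply between three and four objectives. For listed images, three objectives admit an approximation scheme. From four objectives on, the greedy algorithm is optimal up to a factor of $(\log N)^{o(1)}$ unless P = NP. Consequently, no polynomial-time variant or post-processing of an adaptive method, such as the inner approximation algorithm, can guarantee a cardinality within a constant factor of the minimum. In parametric optimization, the same applies from three parameters on.

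We have not shown a lower bound of exactly $\Omega(\log N)$. Under the stronger assumption in Theorem 10, the remaining gap is $(\log\log N)^2$. One factor comes from the length of the walk and the other from the size of its digits. Our reductions for four objectives also rely on the exact value of $\varepsilon$ and say nothing about relaxed approximation factors.
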